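\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{mainthm}[subsubsection]{Main Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\cG}{{\check G}}
\newcommand{\cT}{{\check T}}
\newcommand{\cg}{{\check{\mathfrak g}}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\BT}{{\mathbb T}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\Ql}{{\overline{\mathbb Q}_\ell}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CH}{{\mathcal H}}
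\newcommand{\CM}{{\mathcal M}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Out}{\on{Out}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\Sur}{\on{Sur}}
\newcommand{\Isom}{\on{Isom}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\tr}{\on{tr}}

\begin{document}

\title{The Hecke algebra of a random curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limiting distribution of the $\ell$-adic Hecke algebra of everywhere unramified cusp forms
on a random curve over a finite field, for every split, simply connected, almost simple group.
The local factors with large residual image form a Poisson process on the set of complete
intersections. The frequency of a ring is inversely proportional to its discriminant and to the
number of its automorphisms.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

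\sssec{}

Let $X$ be a smooth projective curve over $\BF_q$. Gaitsgory and Raskin \cite{GR} described the
unramified automorphic functions on $X$ in terms of a union of components of the stack of Langlands
parameters. They conjectured that this union is the whole stack, and that was proved in \cite{OAI}.
The unramified Arthur--Ramanujan conjecture was then deduced in \cite{GLR}.

\medskip

These results concern coefficients in $\Ql$. They do not say over which fields the cusp forms are
defined, or how they are congruent to each other. That information is held by the Hecke algebra over
$\BZ_\ell$, which varies erratically with $X$. So we ask for its distribution.

\medskip

For the multiplicative group this is the question of how class groups are distributed. There the
answer is the law of Cohen and Lenstra \cite{CL}; see \cite{FW,Ac,EVW} for function fields. For
classical modular forms one has Maeda's conjecture and its variants \cite{HM,LS}. We know of no
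non-abelian group for which a limit law for the Hecke algebra has been proved.

\sssec{}

Let $G$ be split, simply connected and almost simple, and let $k$ be a finite field of sufficiently
large characteristic $\ell$. Call a maximal ideal of the Hecke algebra \emph{large} if its residual
parameter has as geometric monodromy the finite simple group attached to the dual group and the
residue field.

\medskip

Let $\CC_k$ be the set of reduced local complete intersections that are finite flat over $\BZ_\ell$
and have residue field $k$. For $R\in \CC_k$, let $D(R)\in \ell^{\BZ_{\geq 0}}$ be its discriminant.

\begin{thm} \label{t:intro}
Let $X$ be a random curve of genus $g$ over $\BF_q$, where $q$ is prime to the order of that finite
simple group and $q\not\equiv 1 \bmod \ell$. Let $q\to\infty$, and then $g\to \infty$. For $R\in\CC_k$,
count the large local factors of the Hecke algebra that are isomorphic to $R$, up to diagram
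automorphisms of $G$. These counts become independent Poisson variables with means
$$\frac{c}{D(R)\cdot |\Aut(R)|}\cdot \prod_{i\geq 1}(1-|k|^{-i}).$$
Here $c$ is an explicit constant that does not depend on $R$. It equals $1$ for $G_2$, $F_4$ and $E_8$.
\end{thm}

The precise form, which also gives independence for different $k$ and $\ell$, is Theorem \ref{t:main}.

\begin{rem}
The group $G$ enters the law only through $c$. For maximal orders, the weight
$1/(D(R)|\Aut(R)|)$ is the one in the mass formulas of Serre \cite{Se} and Bhargava \cite{Bh}.
\end{rem}

\sssec{What is not proved}

After \cite{GR} and \cite{OAI}, the central problem of the subject is the ramified correspondence.
We make no progress on it. This paper is an application of the unramified correspondence, and its
result is more modest than that correspondence.

\medskip

The theorem also has limitations of its own. The limit in $q$ is taken first, and maximal ideals that
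are not large are left out. Only finitely many residue fields are controlled at a time, so we do not
obtain an analog of Maeda's conjecture.

\sssec{The characteristic of the ground field}

Throughout, the characteristic of $\BF_q$ is subject to the conditions of \cite[Sect. 0.1.9]{GR}.
For a given $G$ they exclude finitely many primes.

\ssec{Arithmetic applications}

\sssec{}

For $G_2$, $F_4$ and $E_8$, the numbers of large mod $\ell$ eigensystems of degrees $1,2,3,\ldots$
follow the law of the cycle counts of a large random permutation (Corollary \ref{c:perm}).

\medskip

For every $G$, every ring in $\CC_k$ is a local Hecke algebra, and every finite extension of
$\BQ_\ell$ is a completion of a field of Hecke eigenvalues (Corollary \ref{c:real}).

\medskip

The adjoint Selmer groups of large cusp forms with eigenvalues in $\BZ_\ell$ have the frequencies
that Cohen and Lenstra predict for class groups of real quadratic fields (Theorem \ref{t:Selmer}).

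\ssec{How the proof goes}

\sssec{}

First we identify a large local factor with a Galois deformation ring. The ring theory needed for
this goes back to de Jong \cite{dJ}, and was developed for reductive groups in \cite{BHKT}. What
\cite{GR} and \cite{OAI} supply is that \emph{every} point of \emph{every} such ring comes from a
cusp form. As a result, surjections from the Hecke algebra onto a finite ring $A$ can be counted
as certain Galois covers of $X$.

\sssec{}

Next we average the number of these covers over the moduli of curves. This amounts to counting
components of a Hurwitz stack, which can be done in characteristic zero by a theorem of Dunfield
and Thurston \cite{DT}. This way of computing moments is standard in the study of class groups and
their non-abelian versions; see \cite{Ac,EVW,LWZ}.

\sssec{}

Finally we recover the law from the moments. The sieve we use is a special case of the general
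theory of Sawin and Wood \cite{SW}, and we write it out in full. It can be summed in closed form
because a complete intersection has as many relations as generators. The discriminant comes from
Hensel's lemma. A mass formula for complete intersections (Proposition \ref{p:mass}) shows that no
probability is lost in the limit.

\ssec{Plan of the paper}

\sssec{}

Sect. \ref{s:statement} contains the definitions and the results. In Sect. \ref{s:deduce} we
formulate three inputs and derive the results from them. The inputs are proved in
Sects. \ref{s:Galois}, \ref{s:moments} and \ref{s:ci}.

\sssec{Conventions}

Curves are smooth, projective and geometrically connected, of genus $g\geq 2$. Homomorphisms from
profinite groups are continuous. We write $W(k)$ for the Witt vectors, $M[n]$ for the $n$-torsion
of an abelian group, and $H_2(\Gamma)$ for $H_2(\Gamma,\BZ)$.

\section{The Hecke algebra and its law} \label{s:statement}

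This section introduces the random ring that we study and states what we prove about it.

\ssec{Finite groups attached to $G$}

\sssec{}

Fix a split, simply connected, almost simple group $G$. Let $\cG$ be its dual group over $\BZ$,
which is adjoint, and let $\cg$ be the Lie algebra of $\cG$. Let $Z$ be the kernel of the simply
connected cover $\cG^{\on{sc}}\to \cG$. Let $\Out$ be the group of pinned automorphisms of $\cG$.

\medskip

For a finite field $k$, let $S_k$ be the image of $\cG^{\on{sc}}(k)$ in $\cG(k)$. For a complete
local ring $A$ with residue field $k$, let $\cG(A)^+\subset \cG(A)$ be the preimage of $S_k$.

\sssec{} \label{sss:good}

There is $\ell_0\geq 11$, depending only on $G$, such that the following hold for every finite field
$k$ of characteristic $\ell\geq \ell_0$.

\begin{itemize}

\item[(G1)] The group $S_k$ is non-abelian simple, and it determines $k$ up to isomorphism. Its
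universal central extension is $\cG^{\on{sc}}(k)$, so $H_2(S_k)=Z(k)$. Moreover,
$$\Aut(S_k)=\cG(k)\rtimes (\on{Gal}(k/\BF_\ell)\times \Out).$$

\item[(G2)] We have $[\cg_k,\cg_k]=\cg_k$. The representation $\cg_k$ of $S_k$ is self-dual and
absolutely irreducible.

\item[(G3)] $H^1(S_k,\cg_k)=0$.

\end{itemize}

See \cite[Chapters 2 and 6]{GLS} for (G1), \cite{St} for (G2), and \cite{Vo} for (G3).

\sssec{}

We fix a finite set $\bk$ of pairwise non-isomorphic finite fields of characteristics $\geq \ell_0$.
When $k\in \bk$ is given, $\ell$ denotes its characteristic.

\medskip

A prime power $q$ is \emph{admissible} if it is prime to $|S_k|$ for all $k\in \bk$, and its
characteristic satisfies the conditions of \cite[Sect. 0.1.9]{GR} for $G$. Note that then
$\ell\nmid q$. We only consider admissible $q$.

\ssec{The Hecke algebra}

\sssec{}

Let $X$ be a curve over $\BF_q$. Write $\Pi$ for its \'etale fundamental group and $\pi\subset \Pi$
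for the geometric fundamental group.

\medskip

By \cite{VLaf}, the excursion operators decompose the finite-dimensional space of $\Ql$-valued cusp
forms on $\on{Bun}_G(\BF_q)$. The summands are indexed by conjugacy classes of semi-simple
homomorphisms $\sigma:\Pi\to \cG(\Ql)$. Let $\Sigma$ be the finite set of classes that occur.

\medskip

For $f\in \BZ[\cG^n]^{\cG}$ and $\gamma\in \Pi^n$, the corresponding excursion operator has eigenvalue
$$E_{f,\gamma}(\sigma)=f(\sigma(\gamma_1),\ldots,\sigma(\gamma_n))$$
on the summand indexed by $\sigma$. We let
$$\BT=\BT(X,\ell)\subset \prod_{\sigma\in \Sigma}\Ql$$
be the $\BZ_\ell$-algebra generated by the functions $E_{f,\gamma}$, and call it the Hecke algebra.
Their values are integers of a finite extension of $\BQ_\ell$ (see Sect. \ref{sss:BHKT}). So $\BT$ is
reduced and finite flat over $\BZ_\ell$, and it is the product of its localizations $\BT_\fm$.

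\sssec{}

Let $\fm\subset \BT$ be a maximal ideal with residue field $k$. We say that $\fm$ is \emph{large}
if there is $\bar\sigma:\Pi\to \cG(k)$ such that $\bar\sigma(\pi)=S_k$ and the image of every
$E_{f,\gamma}$ in $k$ is $f(\bar\sigma(\gamma_1),\ldots,\bar\sigma(\gamma_n))$.

\medskip

For a closed point $x\in X$, let $T_x\in \BT$ be the function $\sigma\mapsto \tr\Ad\sigma(\on{Frob}_x)$.
It is the classical Hecke operator at $x$ for the adjoint representation. We will see that these
operators generate $\BT_\fm$ when $\fm$ is large.

\ssec{The main theorem}

\sssec{}

Let $\CC_k$ be the set of isomorphism classes of non-zero reduced rings of the form
$$R=W(k)[\![x_1,\ldots,x_n]\!]/(f_1,\ldots,f_n),\qquad n\geq 0,$$
that are finite over $\BZ_\ell$. Such rings are flat over $\BZ_\ell$, because $\ell,f_1,\ldots,f_n$ is
a system of parameters. Set
$$D(R):=|\Omega_{R/\BZ_\ell}|,\qquad \eta(k):=\prod_{i\geq 1}(1-|k|^{-i}),\qquad
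w(R):=\frac{\eta(k)}{D(R)\cdot |\Aut(R)|}.$$

By a theorem of Tate \cite[Appendix]{MR}, the number $D(R)$ generates the discriminant of $R$ over
$\BZ_\ell$. We will not need this interpretation.

\sssec{}

We choose a curve $X$ of genus $g$ over $\BF_q$ with probability proportional to $1/|\Aut(X)|$, and
write $\BE$ for the expectation. For $k\in \bk$ and $R\in \CC_k$ set
$$N_X(R):=\frac{\#\{\fm \text{ large}\,:\, \BT_\fm\simeq R\}}{|\Out|},\qquad
z_k:=|Z(k)[q-1]|,\qquad c_k:=\frac{z_k}{|\Out|}.$$

We say that a quantity $a(g,q)$ \emph{vanishes in the limit} if
$$\lim_{g\to\infty}\ \limsup_{q\to\infty}\ |a(g,q)|=0,$$
where $q$ runs over admissible prime powers with $q\not\equiv 1\bmod \on{char}(k)$ for all $k\in \bk$.

\begin{mainthm} \label{t:main} \hfill

\smallskip

\noindent{\em(i)} If $\fm$ is large with residue field $k\in \bk$, then $\BT_\fm\in \CC_k$.
The numbers $N_X(R)$ are integers.

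\smallskip

\noindent{\em(ii)} Consider the family $N_X(R)$, indexed by all $k\in \bk$ and all $R\in \CC_k$. The
total variation distance between its law and that of independent Poisson variables with means
$c_k\cdot w(R)$ vanishes in the limit.
\end{mainthm}

\ssec{Consequences}

\sssec{}

We will prove in Proposition \ref{p:mass} that $\sum_{R\in \CC_k}w(R)=1/[k:\BF_\ell]$. Also,
$w(W(k))=\eta(k)/[k:\BF_\ell]$. This gives:

\begin{cor} \label{c:perm}
In the limit, the numbers of large ideals with residue field $k\in \bk$, divided by $|\Out|$, are
independent Poisson variables with means $c_k/[k:\BF_\ell]$. The ideals for which $\BT_\fm$ is \'etale
over $\BZ_\ell$ contribute the fraction $\eta(k)$ of this mean.
\end{cor}

\begin{cor} \label{c:real}
Let $\ell\geq \ell_0$. A local ring with finite residue field $k$ of characteristic $\ell$ is a large
local factor of $\BT(X,\ell)$, for some curve over some $\BF_q$ with $q$ admissible for $\{k\}$, if and
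only if it lies in $\CC_k$. Every finite extension of $\BQ_\ell$ is generated by the eigenvalues of
the operators $T_x$ on some everywhere unramified cuspidal eigenform for $G$.
\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{t:main}, since $w(R)>0$. For the second, take $R$ to be the
ring of integers of the extension and use Theorem \ref{t:Galois}(a) below.
\end{proof}

\sssec{}

Let $\lambda:\BT\to \BZ_\ell$ be a homomorphism that factors through a large $\BT_\fm$. Set
$$\Phi_\lambda:=\Omega_{\BT_\fm/\BZ_\ell}\otimes_{\lambda}\BZ_\ell.$$
This finite group measures the congruences between $\lambda$ and other eigensystems. Since $\BT_\fm$
will turn out to be a deformation ring, $\Phi_\lambda$ is dual to the adjoint Selmer group
$H^1(\Pi,\cg\otimes \BQ_\ell/\BZ_\ell)$ of the parameter of $\lambda$.

\begin{thm} \label{t:Selmer}
Suppose that $\BF_\ell\in \bk$, and let $M$ be a finite abelian $\ell$-group. Then
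$$\BE\,\#\{\lambda\,:\,\Phi_\lambda\simeq M\}-\frac{z_{\BF_\ell}\cdot \eta(\BF_\ell)}{|M|\cdot |\Aut(M)|}$$
vanishes in the limit.
\end{thm}

\section{From moments to the law} \label{s:deduce}

Here we state three inputs, whose proofs are postponed, and deduce Theorems \ref{t:main} and
\ref{t:Selmer} from them.

\ssec{The three inputs}

\sssec{}

Let $A_1,\ldots,A_r$ be finite local rings with residue fields $k_i\in \bk$ of characteristics
$\ell_i$. The $k_i$ need not be distinct. Set
$$\Gamma:=\prod_i \cG(A_i)^+\ \subset\ \widetilde\Gamma:=\prod_i \cG(A_i).$$

The first input describes the quotients of the Hecke algebra. It is proved in Sect. \ref{s:Galois}.

\begin{thm} \label{t:Galois} \hfill

\smallskip

\noindent{\em(a)} Let $\fm$ be large with residue field $k\in \bk$. Then $\BT_\fm$ lies in $\CC_k$, and
it is spanned over $\BZ_\ell$ by the $T_x$.

\smallskip

\noindent{\em(b)} The group $\Out$ acts freely on the set of such ideals. Ideals in the same orbit
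have isomorphic local rings.

\smallskip

\noindent{\em(c)} The following two sets are in bijection:

\begin{itemize}

\item tuples of surjections $u_i:\BT(X,\ell_i)\to A_i$ whose associated maximal ideals are large and
lie in pairwise different $\Out$-orbits;

\item $\widetilde\Gamma$-conjugacy classes of homomorphisms $\sigma:\Pi\to \widetilde\Gamma$ with
$\sigma(\pi)=\Gamma$.

\end{itemize}
\end{thm}

Parts (a) and (b) give Theorem \ref{t:main}(i). We call the tuples in (c) \emph{separated}, and write
$M_X(A_1,\ldots,A_r)$ for their number.

\sssec{}

The second input is the computation of moments. It is proved in Sect. \ref{s:moments}.

\begin{thm} \label{t:moments}
There is $g_0$, depending on $A_1,\ldots,A_r$, such that for $g\geq g_0$ and all admissible $q$,
$$\BE\, M_X(A_1,\ldots,A_r)=\prod_i \bigl|H_2(\cG(A_i)^+)[q-1]\bigr|+O(q^{-1/2}).$$
The implied constant does not depend on $q$.
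\end{thm}

The kernel of $\cG(A_i)^+\to S_{k_i}$ is an $\ell_i$-group. So if $q\not\equiv 1\bmod \ell_i$, the
$i$-th factor equals $z_{k_i}$, by (G1).

\sssec{}

The third input is commutative algebra, proved in Sect. \ref{s:ci}.

\medskip

Let $R\in \CC_k$ and $A=R/\ell^N$, with $N\geq 1$. A \emph{thickening of $A$ of length $j$} is a
surjection $B\to A$ of finite local $\BZ/\ell^N$-algebras whose kernel is killed by the maximal ideal
of $B$ and has dimension $j$ over $k$. Let $\Aut(B/A)$ be the group of automorphisms of $B$ over $A$.

\begin{prop} \label{p:ci} Let $R\in \CC_k$.

\smallskip

\noindent{\em(a)} There is $N_0$ such that for $N\geq N_0$ and every local ring $T$ that is finite flat
over $\BZ_\ell$,
$$|\Isom(R/\ell^N,T/\ell^N)|=D(R)\cdot |\Isom(R,T)|.$$
The same holds for isomorphisms of $W(k)$-algebras.

\smallskip

\noindent{\em(b)} The sum of $1/|\Aut(B/A)|$ over the isomorphism classes of thickenings of
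$A=R/\ell^N$ of length $j$ is finite and equals $1/|GL_j(k)|$.
\end{prop}

\begin{prop} \label{p:mass}
We have $\sum_{R\in \CC_k}w(R)=1/[k:\BF_\ell]$.
\end{prop}

\ssec{The sieve} \label{ss:sieve}

\sssec{} \label{sss:sequence}

Suppose that some quantity does not vanish in the limit. Then there are $\epsilon>0$ and an unbounded
set of genera, for each of which the quantity exceeds $\epsilon$ in absolute value for arbitrarily
large $q$. There are only countably many tuples $(A_1,\ldots,A_r)$. Hence, by Theorem \ref{t:moments},
we can choose a sequence of such pairs $(g,q)$ along which the $z_k$ are constant and
\begin{equation} \label{e:moments}
\BE\, M_X(A_1,\ldots,A_r)\longrightarrow \prod_i z_{k_i}\quad \text{for all tuples } (A_1,\ldots,A_r).
\end{equation}
It is therefore enough to prove convergence along every sequence with these two properties. We fix
one for the rest of the section.

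\sssec{}

Fix $k$ and put $b=|k|$. Let $\binom{d}{j}_b$ be the number of subspaces of codimension $j$ in $k^d$,
and set $e_j(d):=b^{j(j-1)/2}\binom{d}{j}_b$. Induction on $t$, using
$\binom{d}{t}_b=\binom{d-1}{t-1}_b+b^t\binom{d-1}{t}_b$, gives
$$\sum_{j=0}^t(-1)^je_j(d)=(-1)^t\, b^{t(t+1)/2}\binom{d-1}{t}_b\qquad (d\geq 1).$$
Since $\binom{d-1}{t}_b\leq \binom{d}{t+1}_b$, we get for all $d\geq 0$
\begin{equation} \label{e:Bonferroni}
\Bigl|\mathbf 1_{d=0}-\sum_{j=0}^t(-1)^je_j(d)\Bigr|\leq e_{t+1}(d).
\end{equation}

We will also use Euler's identity, in which the series converges absolutely:
\begin{equation} \label{e:Euler}
\sum_{j\geq 0}(-1)^j a_j(k)=\eta(k),\qquad
a_j(k):=\frac{b^{j(j-1)/2}}{|GL_j(k)|}=\prod_{i=1}^j\frac{1}{b^i-1}.
\end{equation}

\sssec{}

Let $A=R/\ell^N$ with $R\in \CC_k$, and let $u:\BT_\fm\to A$ be a surjection. Let $I$ be the kernel of
$\BT_\fm/\ell^N\to A$, and set $d(u):=\dim_k(I/\fm I)$. By Nakayama's lemma, $d(u)=0$ if and only if $u$
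induces an isomorphism $\BT_\fm/\ell^N\simeq A$.

\medskip

A subspace of codimension $j$ in $I/\fm I$ is the same as a factorization of $u$ through a surjection
onto a thickening $B$ of length $j$, taken up to isomorphism. The group $\Aut(B/A)$ acts freely on the
surjections onto $B$. Hence
\begin{equation} \label{e:factor}
\sum_{u}\binom{d(u)}{j}_b=\sum_{B\to A}\frac{|\Sur(\BT_\fm,B)|}{|\Aut(B/A)|}.
\end{equation}

\sssec{} \label{sss:sieve}

Now take $R_i\in \CC_{k_i}$ for $i=1,\ldots,r$, with repetitions allowed. Take $N$ so large that
Proposition \ref{p:ci}(a) applies to all of them, and put $A_i=R_i/\ell_i^N$. In the sums below, $(u_i)$
runs over the separated tuples of surjections onto $(A_i)$.

\medskip

By \eqref{e:factor}, \eqref{e:moments} and Proposition \ref{p:ci}(b), for all $j_1,\ldots,j_r$,
$$\BE\sum_{(u_i)}\prod_i e_{j_i}(d(u_i))\longrightarrow \prod_i z_{k_i}\, a_{j_i}(k_i).$$

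By \eqref{e:Bonferroni}, the difference between $\prod_i\mathbf 1_{d(u_i)=0}$ and
$\prod_i\sum_{j\leq t}(-1)^je_j(d(u_i))$ is at most
$$\sum_{\max(j_1,\ldots,j_r)=t+1}\ \prod_i e_{j_i}(d(u_i))$$
in absolute value. We sum this error over $(u_i)$, take the expectation and pass to the limit. The
result is the $(t+1)$-st shell of a convergent multiple series, so it tends to $0$ as $t\to\infty$.
With \eqref{e:Euler} we conclude that
\begin{equation} \label{e:sieved}
\BE\,\#\{(u_i)\,:\, d(u_i)=0\text{ for all }i\}\longrightarrow \prod_i z_{k_i}\,\eta(k_i).
\end{equation}

\ssec{Proof of Theorem \ref{t:main}(ii)}

\sssec{}

By Proposition \ref{p:ci}(a), a tuple of large ideals $(\fm_i)$ in pairwise different orbits
contributes to the count in \eqref{e:sieved} only if $\BT_{\fm_i}\simeq R_i$ for all $i$. In that case it
contributes $\prod_i D(R_i)|\Aut(R_i)|$. Each orbit has $|\Out|$ elements.

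\medskip

So the expected number of $r$-tuples of distinct orbits whose local rings are $R_1,\ldots,R_r$ tends to
$\prod_i c_{k_i}w(R_i)$. These numbers are the mixed factorial moments of the variables $N_X(R)$. By the
method of moments, every finite subfamily converges in law to independent Poisson variables with
the stated means.

\sssec{}

A large ideal with residue field $k$ gives $[k:\BF_\ell]$ surjections onto $k$. By \eqref{e:moments} and
Proposition \ref{p:mass},
$$\BE\sum_{R\in \CC_k}N_X(R)=\frac{\BE\, M_X(k)}{[k:\BF_\ell]\cdot|\Out|}\longrightarrow
\frac{c_k}{[k:\BF_\ell]}=\sum_{R\in \CC_k}c_k\, w(R).$$

Given $\epsilon>0$, choose a finite set $F$ of rings outside which the means add up to less than
$\epsilon$. Then eventually $\BE\sum_{R\notin F}N_X(R)<\epsilon$. So in both families all the variables
outside $F$ vanish with probability greater than $1-\epsilon$. The variables in $F$ take values in a
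countable discrete set, where convergence in law implies convergence in total variation.

\qed[Theorem \ref{t:main}]

\ssec{Proof of Theorem \ref{t:Selmer}}

\sssec{}

Let $|M|=\ell^a$, take $N>2a$, and put $\Lambda=\BZ/\ell^N$. For a homomorphism $\mu:\BT\to \Lambda$ that
factors through a large $\BT_\fm$, set $\Phi_\mu:=\Omega_{\BT_\fm/\BZ_\ell}\otimes_\mu \Lambda$.

\medskip

For a finite $\Lambda$-module $M'$, a surjection from $\BT_\fm$ onto the square-zero extension
$\Lambda\oplus M'$ is the same as a pair $(\mu,\,\Phi_\mu\twoheadrightarrow M')$. By \eqref{e:moments}, the
expected number of such pairs tends to $z_{\BF_\ell}$, for every $M'$.

\medskip

We run the sieve of Sect. \ref{ss:sieve} with $r=1$ and with $\Lambda$-modules in place of rings. Thus
$d$ is the number of generators of $\ker(\Phi_\mu\to M)$, and a thickening is a surjection $M'\to M$ with
kernel isomorphic to $\BF_\ell^j$. The module $M$ has no free summand, so
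$|\on{Ext}^1_\Lambda(M,\BF_\ell^j)|=|\Hom(M,\BF_\ell^j)|$. Hence the thickenings of length $j$ again have
total mass $1/|GL_j(\BF_\ell)|$. The sieve gives
$$|\Aut(M)|\cdot \BE\,\#\{\mu\,:\,\Phi_\mu\simeq M\}\longrightarrow z_{\BF_\ell}\cdot \eta(\BF_\ell).$$

\sssec{}

It remains to see that the $\mu$ with $\Phi_\mu\simeq M$ are $|M|$ times as numerous as the $\lambda$ with
$\Phi_\lambda\simeq M$. Present $\BT_\fm$ by $n$ equations in $n$ variables. Then $\Phi$ is the cokernel of
the transposed Jacobian matrix at the given point. The condition that this cokernel be isomorphic to $M$ depends
only on the matrix modulo $\ell^{a+1}$, and it implies that the determinant has valuation $a$.
The claim now follows from Lemma \ref{l:Hensel} below, with $T=\BZ_\ell$.

\qed[Theorem \ref{t:Selmer}]

\section{Proof of Theorem \ref{t:Galois}} \label{s:Galois}

We first study subgroups of $\cG(A)^+$, then deformation rings, and then bring in the Langlands
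correspondence. Throughout, $k\in \bk$.

\ssec{Subgroups of $\cG(A)^+$}

\begin{lem} \label{l:traces}
Let $A$ be a complete local ring with residue field $k$. The elements $\tr\Ad(h)$, for $h\in \cG(A)^+$,
generate $A$ as an abelian group.
\end{lem}

\begin{proof}
Let $\varphi:SL_2\to \cG$ correspond to a long root. Over $\BQ$, the restriction of $\cg$ to $SL_2$ is the
sum of one adjoint, $m$ standard and $m'$ trivial representations. Hence
$\tr\Ad\varphi(h)=F(\tr h)$, where $F(t)=t^2+mt+m'-1$. Every $t\in A$ is the trace of an element of
$SL_2(A)$. We have $F(t+1)-F(t)-F(1)+F(0)=2t$, and $2$ is invertible in $A$.
\end{proof}

\sssec{} \label{sss:submodules}

Taking $A=k$, we see that the Galois twists of the representation $\cg_k$ of $S_k$ are pairwise
non-isomorphic. With (G2), this shows that $\cg_k$ is an irreducible $\BF_\ell[S_k]$-module with
endomorphism field $k$. So for a finite-dimensional $k$-vector space $V$, every $S_k$-stable subgroup of
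$\cg_k\otimes_k V$ has the form $\cg_k\otimes_k V'$.

\medskip

An element of $\cG(\bar k)$ that centralizes $S_k$ acts on $\cg_{\bar k}$ by a scalar. The scalar is $1$,
because the bracket is preserved, so the element is trivial. Also $\cg_k^{S_k}=0$. By induction on the
length, the centralizer of $\cG(A)^+$ in $\cG(A)$ is trivial for every finite local $A$ with residue
field $k$.

\medskip

The next lemma is a version of a familiar criterion of Serre and Boston.

\begin{lem} \label{l:onto}
Let $A$ be a finite local ring with residue field $k$. Let $H\subset \cG(A)^+$ be a proper subgroup that
maps onto $S_k$. Then there is a surjection $A\to k[\epsilon]$, inducing the identity on $k$, such that the
image of $H$ is conjugate to $S_k\subset \cG(k[\epsilon])$ by an element that reduces to $1$.
\end{lem}

\begin{proof}
Let $\fn$ be the maximal ideal of $A$, and let $K_i$ be the kernel of $\cG(A)\to \cG(A/\fn^i)$. Then
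$K_i/K_{i+1}=\cg_k\otimes \fn^i/\fn^{i+1}$, and commutators induce the Lie bracket. By (G2), a subgroup
of $K_1$ that maps onto $K_1/K_2$ is all of $K_1$. So the image of $H$ in $\cG(A/\fn^2)^+$ is still proper,
and we may assume that $\fn^2=0$.

\medskip

By Sect. \ref{sss:submodules}, $H\cap K_1=\cg_k\otimes V$ for a proper subspace $V\subset \fn$. We claim that
$\ell\in V$. Let $x_\alpha$ be a root subgroup and $v=x_\alpha(1)$. There is $y\in K_1$ with $vy\in H$.
On $\cg_k$ we have
$$\sum_{i=0}^{\ell-1}\Ad(v)^{-i}=(\Ad(v)^{-1}-1)^{\ell-1}=0.$$
Hence $H$ contains $(vy)^\ell=v^\ell=x_\alpha(\ell)$, which proves the claim.

\medskip

Choose a hyperplane $V'\subset \fn$ containing $V$. Then $A/V'\simeq k[\epsilon]$, and the image of $H$ in
$\cG(k[\epsilon])$ maps isomorphically to $S_k$. We conclude by (G3).
\end{proof}

\sssec{} \label{sss:perfect}

The commutator subgroup of $\cG(k[\epsilon])^+$ contains $\cg_k\otimes \epsilon$, by (G2). Applying the
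lemma to the commutator subgroup of $\cG(A)^+$, we find that $\cG(A)^+$ is perfect.

\ssec{Deformation rings}

\sssec{}

Fix $\bar\sigma:\Pi\to \cG(k)$ with $\bar\sigma(\pi)=S_k$. By (G2) and Poincar\'e duality,
$H^0(\pi,\cg_k)=H^2(\pi,\cg_k)=0$. So $H^1(\Pi,\cg_k)$ and $H^2(\Pi,\cg_k)$ are the invariants and the
coinvariants of Frobenius on $H^1(\pi,\cg_k)$. In particular, they have the same dimension $n$.

\medskip

By Mazur's theory (see \cite{Ma} and \cite[Sect. 5]{BHKT}), $\bar\sigma$ has a universal deformation
$\sigma^{\on{univ}}$ over a ring of the form
$$R_{\bar\sigma}=W(k)[\![x_1,\ldots,x_n]\!]/(f_1,\ldots,f_n).$$
For a homomorphism $u$ out of $R_{\bar\sigma}$, we write $\sigma_u:=u\circ \sigma^{\on{univ}}$.

\begin{lem} \label{l:surj}
Let $A$ be a finite local ring with residue field $k$. A $W(k)$-algebra homomorphism
$u:R_{\bar\sigma}\to A$ is surjective if and only if $\sigma_u(\pi)=\cG(A)^+$.
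\end{lem}

\begin{proof}
The ``if'' direction follows from Lemma \ref{l:traces}. Conversely, suppose that $u$ is surjective and
that $\sigma_u(\pi)$ is a proper subgroup. Lemma \ref{l:onto} gives a surjection
$R_{\bar\sigma}\to k[\epsilon]$ for which the deformation of $\bar\sigma|_\pi$ is trivial. This is a non-zero
class in $H^1(\Pi,\cg_k)$ that dies in $H^1(\pi,\cg_k)$, and there is no such class.
\end{proof}

\sssec{} \label{sss:span}

By compactness, $\sigma^{\on{univ}}(\pi)=\cG(R_{\bar\sigma})^+$. So, by Lemma \ref{l:traces}, the elements
$\tr\Ad\sigma^{\on{univ}}(\gamma)$, for $\gamma\in \pi$, generate $R_{\bar\sigma}$ as an abelian group.

\medskip

The next proposition follows \cite{dJ} and \cite[Sect. 5]{BHKT}. In our situation its proof is short.

\begin{prop} \label{p:R}
The ring $R_{\bar\sigma}$ lies in $\CC_k$.
\end{prop}

\begin{proof}
Suppose that $R_{\bar\sigma}/\ell$ is infinite. Then it has a one-dimensional quotient domain. Normalizing
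it, we get a local homomorphism $u:R_{\bar\sigma}\to k'[\![t]\!]$ with infinite image, where $k'$ is finite.

\medskip

De Jong's conjecture, proved for $\ell\neq 2$ in \cite{Ga}, says that every representation
$\Pi\to GL_m(k'(\!(t)\!))$ has finite image on $\pi$. Apply it to $\Ad\sigma_u$. By Sect. \ref{sss:span}, the
image of $u$ is then finite, a contradiction. So $R_{\bar\sigma}$ is finite, and hence flat, over $\BZ_\ell$.

\medskip

To see that it is reduced, it suffices to show that every $\BZ_\ell$-algebra homomorphism
$u:R_{\bar\sigma}\to E[\epsilon]$ lands in $E$, for $E$ a finite extension of $\BQ_\ell$. Let $\mathcal L$ be
the local system $\Ad\sigma_u \bmod \epsilon$. It is absolutely irreducible and has trivial determinant,
so it is pure by \cite[Th\'eor\`eme VII.6]{LLaf}. By \cite{De}, $H^1(\pi,\on{End}(\mathcal L))$ is pure of
weight $1$, so it has no Frobenius invariants. Hence $\Ad\sigma_u|_\pi$ is a trivial deformation, and its
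traces lie in $E$. We conclude by Sect. \ref{sss:span}.
\end{proof}

\ssec{Comparison with cusp forms}

\sssec{}

The following is the only place where geometric Langlands is used.

\begin{thm}[\cite{GR}, \cite{OAI}] \label{t:aut}
If the image of $\sigma:\Pi\to \cG(\Ql)$ lies in no proper parabolic subgroup, then $\sigma\in \Sigma$.
\end{thm}

Indeed, \cite[Corollary 1.5.8 and Remark 1.5.9]{GR} produce a cusp form with parameter $\sigma$, provided
that \cite[Conjecture 1.3.10]{GR} holds. Over $\overline\BF_q$, under the same conditions on the
characteristic, that conjecture is the main theorem of \cite{OAI}. The excursion operators used there
agree with those of \cite{VLaf}, by \cite{AGKRRV}.

\sssec{} \label{sss:BHKT}

We also use two facts from \cite[Theorems 4.5 and 4.8]{BHKT}. First, over an algebraically closed field,
two homomorphisms to $\cG$ give the same values to all the $E_{f,\gamma}$ if and only if their
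semi-simplifications are conjugate. Second, every $\sigma:\Pi\to \cG(\Ql)$ is conjugate to a homomorphism
into $\cG(\mathcal O_E)$, for a finite extension $E$ of $\BQ_\ell$.

\begin{prop} \label{p:RT}
Let $\bar\sigma$ be as above. There are a large ideal $\fm\subset \BT$ and an isomorphism
$\BT_\fm\simeq R_{\bar\sigma}$ that sends each $E_{f,\gamma}$ to $E_{f,\gamma}(\sigma^{\on{univ}})$. Every large
ideal with residue field $k$ arises in this way.
\end{prop}

\begin{proof}
By Proposition \ref{p:R}, the ring $R_{\bar\sigma}$ embeds into $\prod_u\Ql$, where $u$ runs over the
$\BZ_\ell$-algebra homomorphisms $R_{\bar\sigma}\to \Ql$. Each $\Ad\sigma_u$ is irreducible, so
$\sigma_u\in \Sigma$ by Theorem \ref{t:aut}. Evaluation at the $\sigma_u$ thus gives a homomorphism
$\BT\to R_{\bar\sigma}$ with the required effect on the generators. It is surjective by
Sect. \ref{sss:span}. It factors through some $\BT_\fm$, and this $\fm$ is large.

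\medskip

For injectivity, let $\sigma\in \Sigma$ be such that evaluation at $\sigma$ factors through $\BT_\fm$. We must
show that $\sigma$ is conjugate to some $\sigma_u$. Evaluation induces an embedding
$k\to \overline\BF_\ell$. By Sect. \ref{sss:BHKT}, we may assume that $\sigma$ takes values in
$\cG(\mathcal O_E)$, and its reduction has semi-simplification conjugate to $\bar\sigma$.

\medskip

Since $\bar\sigma$ lies in no proper Levi subgroup, the reduction itself is conjugate to $\bar\sigma$.
After enlarging $E$ and conjugating, it equals $\bar\sigma$. Then $\sigma$ is a deformation of $\bar\sigma$ over
the ring of elements of $\mathcal O_E$ with residue in $k$, as required.

\medskip

The last claim follows from the definition of a large ideal.
\end{proof}

\ssec{End of the proof}

\sssec{Part (a)}

The first claim follows from Propositions \ref{p:R} and \ref{p:RT}. The $\BZ_\ell$-span of the $T_x$ is
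closed in $\BT_\fm$. By Chebotarev's theorem it contains all the traces of $\Ad\sigma^{\on{univ}}$, so it is
everything.

\sssec{Part (b)} \label{sss:orbits}

Suppose that $\bar\sigma$ and $\bar\sigma'$ give the same homomorphism $\BT\to k$. By Sect. \ref{sss:BHKT},
they are conjugate by an element of $\cG(\bar k)$. This element is unique by Sect. \ref{sss:submodules},
so it lies in $\cG(k)$. Hence the large ideals with residue field isomorphic to $k$ correspond to the
orbits of $\cG(k)\rtimes \on{Gal}(k/\BF_\ell)$ on the set of all $\bar\sigma$. The group $\Out$ acts on these
orbits, and it preserves the deformation rings.

\medskip

Since $S_k$ has trivial centralizer, $\bar\sigma$ is determined by the surjection
$\bar\sigma|_\pi:\pi\to S_k$. The group $\Aut(S_k)$ acts freely on such surjections, and two of them lie in
the same orbit exactly when they have the same kernel. By (G1), $\Out$ therefore acts freely on the large
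ideals. Moreover, two large ideals lie in the same $\Out$-orbit if and only if their kernels in $\pi$
coincide. This includes the case of different residue fields, because $S_k$ determines $k$.

\sssec{Part (c)}

For $r=1$, the bijection follows from Sect. \ref{sss:orbits}, Proposition \ref{p:RT} and
Lemma \ref{l:surj}.

\medskip

In general, a tuple of surjections through large ideals gives a homomorphism $\sigma:\Pi\to\widetilde\Gamma$
such that $\sigma(\pi)\subset\Gamma$ maps onto each factor. Surjections onto non-abelian simple groups are
jointly surjective exactly when their kernels are pairwise different. So the tuple is separated if and
only if $\sigma(\pi)$ maps onto $\prod_i S_{k_i}$. It remains to show that in this case $\sigma(\pi)=\Gamma$.

\medskip

By induction, $\sigma(\pi)$ maps onto both $\prod_{i<r}\cG(A_i)^+$ and $\cG(A_r)^+$. If it is a proper
subgroup, then by Goursat's lemma these two groups have surjections onto one simple group that agree on
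$\sigma(\pi)$. That simple group is non-abelian by Sect. \ref{sss:perfect}. So the two surjections factor
through $\prod_{i<r}S_{k_i}$ and $S_{k_r}$. This contradicts the surjectivity onto $\prod_i S_{k_i}$.

\qed[Theorem \ref{t:Galois}]

\section{Proof of Theorem \ref{t:moments}} \label{s:moments}

We express the moment as a point count on a Hurwitz stack, and find the components of this stack
from characteristic zero.

\ssec{Diagonal automorphisms}

\begin{lem} \label{l:trivial}
We have $H_2(\Gamma)=\prod_i H_2(\cG(A_i)^+)$, and $\widetilde\Gamma$ acts trivially on this group.
\end{lem}

\begin{proof}
The factors of $\Gamma$ are perfect, so the first claim is the K\"unneth formula. For the second we may
take $\Gamma=\cG(A)^+$. The prime-to-$\ell$ part of $H_2(\Gamma)$ is $Z(k)$, on which $\cG(k)$ acts trivially.

\medskip

Let $\cT\subset \cG$ be the split maximal torus, and embed $\cT(k)$ into $\cG(A)$ by Teichm\"uller lifts. We
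have $\cG(A)=\Gamma\cdot \cT(k)$, and $\cT(k)$ has order prime to $\ell$. So it suffices to show that $\cT(k)$
acts trivially on $H_2(\Gamma)/\ell$, or on its dual $H^2(\Gamma,\BF_\ell)$.

\medskip

Let $U\subset \Gamma$ be the preimage of the standard maximal unipotent subgroup of $S_k$. It is a Sylow
$\ell$-subgroup, so $H^2(\Gamma,\BF_\ell)$ embeds into $H^2(U,\BF_\ell)$. The group $U$ has a $\cT(k)$-stable
normal series whose quotients are sums of copies of $k$. On each copy $\cT(k)$ acts trivially or through a
root. Let $|k|=\ell^m$. By the Hochschild--Serre spectral sequence and the cohomology of elementary
abelian groups, every character of $\cT(k)$ in $H^2(U,\overline\BF_\ell)$ has the form
$$\chi=\ell^i\beta+\ell^j\beta',\qquad 0\leq i,j<m,$$
where each of $\beta,\beta'$ is a root or zero.

\medskip

If $\chi$ occurs in $H^2(\Gamma,\overline\BF_\ell)$, then it is trivial on $\cT(k)\cap \Gamma$. So its pairing
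with every coroot is divisible by $\ell^m-1$. But this pairing has absolute value at most
$6\ell^{m-1}<\ell^m-1$, since $\ell\geq 11$. Hence $\chi=0$.
\end{proof}

\ssec{The Hurwitz stack}

\sssec{}

Let $\CM_g$ be the moduli stack of curves over $\BZ[1/|\Gamma|]$. Let $\CH\to \CM_g$ be the finite \'etale
cover that classifies Teichm\"uller structures of level $\Gamma$, as in \cite[Sect. 5]{DM}. Its geometric
fiber over $X$ is $\Sur(\pi,\Gamma)/\Gamma$. The group $\widetilde\Gamma/\Gamma$ acts freely on the fibers. Let
$\CH'\to \CM_g$ be the quotient.

\medskip

Recall that $\Pi\simeq \pi\rtimes \widehat\BZ$, and that $\Gamma$ has trivial centralizer in $\widetilde\Gamma$.
So a surjection $\pi\to \Gamma$ extends to $\Pi\to \widetilde\Gamma$ if and only if Frobenius fixes its
$\widetilde\Gamma$-conjugacy class, and the extension is then unique. By Theorem \ref{t:Galois}(c),
$M_X(A_1,\ldots,A_r)$ is the number of $\BF_q$-points of the fiber of $\CH'$ over $X$. Hence
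\begin{equation} \label{e:ratio}
\BE\, M_X(A_1,\ldots,A_r)=\frac{\#\CH'(\BF_q)}{\#\CM_g(\BF_q)},
\end{equation}
where points are weighted by the inverse orders of their automorphism groups.

\sssec{}

A surjection $\pi\to \Gamma$ pulls back $H^2(\Gamma,\BQ/\BZ)$ to the second cohomology of the geometric curve.
Composing with the trace map, we get an element of the Tate twist $H_2(\Gamma)(-1)$. This construction
works in families, and defines a morphism
\begin{equation} \label{e:inv}
\CH\to H_2(\Gamma)(-1)
\end{equation}
to a finite \'etale scheme over $\BZ[1/|\Gamma|]$. Over $\mathbb C$ it takes the image of the fundamental class.

\medskip

We use two known results. By \cite[Sect. 6]{DT}, for $g\geq g_0(\Gamma)$ the image of the fundamental class
gives a bijection from the set of mapping class group orbits on $\Sur(\pi,\Gamma)/\Gamma$ to $H_2(\Gamma)$. By
\cite[Theorem 5.13]{DM}, the number of these orbits equals the number of connected components of each
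geometric fiber of $\CH$ over $\BZ[1/|\Gamma|]$.

\medskip

Let $g\geq g_0(\Gamma)$, and let $q$ be admissible, so that it is prime to $|\Gamma|$. The map \eqref{e:inv} is
surjective over $\overline\BF_q$, as one sees by lifting one curve to characteristic zero. By the count of
components, it identifies $\pi_0(\CH_{\overline\BF_q})$ with $H_2(\Gamma)(-1)$.

\sssec{}

By Lemma \ref{l:trivial}, the same set indexes the components of $\CH'_{\overline\BF_q}$. Frobenius acts on it
as multiplication by $q^{\pm 1}$. So the number of Frobenius-stable components is $|H_2(\Gamma)[q-1]|$.

\medskip

The Deligne--Mumford stacks $\CH'$ and $\CM_g$ are smooth of finite type over $\BZ[1/|\Gamma|]$, of relative
dimension $3g-3$. The geometric fibers of $\CM_g$ are connected. The Lang--Weil estimate, which is uniform
in the characteristic, shows that \eqref{e:ratio} equals
$$|H_2(\Gamma)[q-1]|+O(q^{-1/2}).$$

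\qed[Theorem \ref{t:moments}]

\section{Counting complete intersections} \label{s:ci}

This section proves Propositions \ref{p:ci} and \ref{p:mass}. It is independent of the two preceding
ones. We write $W=W(k)$ and $b=|k|$.

\ssec{Hensel's lemma with multiplicities}

\sssec{}

Let $f=(f_1,\ldots,f_n)$ be elements of the maximal ideal of $W[\![x_1,\ldots,x_n]\!]$. Let $J$ be their
Jacobian matrix and $\delta=\det J$. Let $T$ be a local $W$-algebra that is finite flat over $W$. A
\emph{point} will mean an $n$-tuple of elements of the maximal ideal of $T$.

\begin{lem} \label{l:Hensel}
Let $N>2a\geq 0$, and consider only points $y$ with $\ell^a\in \delta(y)T$. This condition depends only on
$y \bmod \ell^{a+1}$.

\smallskip

\noindent{\em(a)} If $f(y)\equiv 0\bmod \ell^N$, there is a unique $y'\equiv y\bmod \ell^{N-a}$ with $f(y')=0$.

\smallskip

\noindent{\em(b)} A given $y'$ with $f(y')=0$ arises from exactly $|T/\delta(y')T|$ classes $y\bmod \ell^N$.
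\end{lem}

\begin{proof}
Changing $y$ by a multiple of $\ell^{a+1}$ changes $\delta(y)$ by an element of $\ell\delta(y)T$. So it does not
change the ideal $\delta(y)T$. By Cramer's rule, $\ell^aJ(y)^{-1}$ has entries in $T$.

\medskip

(a) Put $v=-J(y)^{-1}f(y)\in \ell^{N-a}T^n$. Then $f(y+v)\equiv 0\bmod \ell^{2(N-a)}$, and $2(N-a)>N$.
Iteration gives $y'$. Suppose that two exact solutions differ by $v\in \ell^sT^n$, with $s>a$. Then
$Jv\in \ell^{2s}T^n$, so $v\in \ell^{2s-a}T^n$. Repeating this, we get $v=0$.

\medskip

(b) For $v\in \ell^{N-a}T^n$ we have $f(y'+v)\equiv J(y')v \bmod \ell^N$. Every element of the kernel of
$J(y')$ on $(T/\ell^N)^n$ is divisible by $\ell^{N-a}$. So the required number is the order of this kernel,
which equals the order of the cokernel. The cokernel is $T^n/J(y')T^n$, since the latter is killed by
$\ell^a$. Finally, the determinant of $J(y')$ over $\BZ_\ell$ is the norm of $\delta(y')$.
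\end{proof}

\ssec{Proof of Proposition \ref{p:ci}}

\sssec{Part (a)}

Write $R=W[\![x_1,\ldots,x_n]\!]/(f)$. The module $\Omega_{R/\BZ_\ell}$ is the cokernel of the transpose of
$J$, and it is finite because $R$ is reduced. So $D(R)=|R/\delta R|$. Choose $a$ with $\ell^a\in \delta R$, and
let $N>2a$.

\medskip

Fix an isomorphism between the residue fields of $R$ and $T$, and count only the maps that induce it.
This makes $T$ a $W$-algebra, and all the maps $W$-linear. An isomorphism $R/\ell^N\to T/\ell^N$ is given by
a point $y\bmod \ell^N$ with $f(y)\equiv 0$. It satisfies $\ell^a\in \delta(y)T+\ell^NT$, and hence
$\ell^a\in \delta(y)T$.

\medskip

By flatness, a homomorphism $R\to T$ or $R/\ell^N\to T/\ell^N$ is an isomorphism if and only if it is one
modulo $\ell$. So Lemma \ref{l:Hensel} gives a map from $\Isom_W(R/\ell^N,T/\ell^N)$ to $\Isom_W(R,T)$, all
of whose fibers have $D(R)$ elements.

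\sssec{Part (b)} \label{sss:generators}

Let $s$ be the embedding dimension of $R/\ell$, and put $P=W[\![x_1,\ldots,x_s]\!]$. Take any surjection of
$W$-algebras $P/\ell^N\to A$, with kernel $I$. By flatness, $I/\ell I$ is the kernel of $P/\ell\to R/\ell$.
The ring $R/\ell$ is an Artinian complete intersection, so the minimal number of generators of $I$ is $s$.

\medskip

Consider thickenings together with an identification of the kernel with $k^j$. Their isomorphism classes
form the group $\on{Exal}_{\BZ/\ell^N}(A,k^j)$, and each has automorphism group $\on{Der}(A,k^j)$. Since
$P/\ell^N$ is formally smooth over $\BZ/\ell^N$, there is an exact sequence
$$0\to \on{Der}(A,k^j)\to \on{Der}(P/\ell^N,k^j)\to \Hom_P(I,k^j)\to \on{Exal}_{\BZ/\ell^N}(A,k^j)\to 0.$$
Both middle terms have $b^{sj}$ elements. So the outer terms have the same order, and the total mass is $1$.
Forgetting the identification of the kernel divides the mass by $|GL_j(k)|$.

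\qed[Proposition \ref{p:ci}]

\ssec{Proof of Proposition \ref{p:mass}}

\sssec{}

A ring in $\CC_k$ has $[k:\BF_\ell]$ structures of $W$-algebra over $\BZ_\ell$. So we must prove that
\begin{equation} \label{e:mass}
\sum_R\frac{1}{D(R)\cdot |\Aut_W(R)|}=\frac{1}{\eta(k)},
\end{equation}
where $R$ now runs over isomorphism classes of $W$-algebras. We compute the part of the sum in which $R/\ell$
has embedding dimension $s$. Set $\eta_s:=\prod_{i=1}^s(1-b^{-i})$.

\sssec{} \label{sss:random}

Let $P=W[\![x_1,\ldots,x_s]\!]$ and $\fn=(\ell)+(x_1,\ldots,x_s)^2$. Choose $f\in \fn^s$ at random for the Haar
measure, and put $T_f=P/(f)$. We claim that almost surely $T_f\in \CC_k$.

\medskip

In $P/\ell$, a non-maximal prime ideal meets the image of $\fn$ in a closed subgroup of infinite index,
which has measure zero. Choosing the $f_i$ one at a time, we see that almost surely they form a system of
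parameters modulo $\ell$.

\medskip

Assume this, and condition on $h=f-f(0)$. The constant term $f(0)$ is still uniformly distributed in
$(\ell W)^s$. The homomorphism
$$W[\![y_1,\ldots,y_s]\!]\to P,\qquad y_i\mapsto h_i,$$
is finite flat. It is generically \'etale, because both rings are domains of characteristic zero. So its
discriminant is a non-zero power series, whose zeros in $(\ell W)^s$ have measure zero. The ring $T_f$ is the
fiber at $-f(0)$, and the claim follows.

\sssec{}

Fix $R$ such that $R/\ell$ has embedding dimension $s$, and put $A=R/\ell^N$ with $N$ large. We compute the
expected number of $W$-algebra isomorphisms $T_f/\ell^N\to A$.

\medskip

There are $(|A|/b)^s\eta_s$ surjections of $W$-algebras $P\to A$. The kernel of each is a subgroup of $\fn$ of
index $|A|/b^{s+1}$. By Sect. \ref{sss:generators}, $s$ random elements of this kernel generate it modulo
$\ell^N$ with probability $\eta_s$. So the expected number is
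$$\Bigl(\frac{|A|}{b}\Bigr)^s\eta_s\cdot \Bigl(\frac{b^{s+1}}{|A|}\Bigr)^s\eta_s=b^{s^2}\eta_s^2.$$

By Proposition \ref{p:ci}(a), it also equals $D(R)\cdot |\Aut_W(R)|\cdot \on{Prob}(T_f\simeq R)$. By
Sect. \ref{sss:random}, these probabilities add up to $1$. Note that $\CC_k$ is countable, again by
Proposition \ref{p:ci}(a). Hence the left-hand side of \eqref{e:mass} is
$$\sum_{s\geq 0}\frac{b^{-s^2}}{\eta_s^2}.$$
This equals $1/\eta(k)$, by the classical identity that sorts partitions according to their Durfee square.

\qed[Proposition \ref{p:mass}]

\end{document}
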